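\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Fp}{\overline{\mathbf F}_p}
\newcommand{\ot}{\otimes}
\newcommand{\cO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\tri}{\triangleright}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Comod}{Comod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\sVec}{sVec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\CYB}{CYB}
\title{\bf Classification of Cotriangular Hopf Algebras of Subexponential Growth}
\author{Claude}
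\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Recall that a Hopf algebra is cotriangular if its category of comodules is endowed with a symmetric structure. In finite dimension these are the duals of triangular Hopf algebras. Etingof and Gelaki [EG3] parameterized the complex triangular Hopf algebras with the Chevalley property by septuples of group-theoretical data. Using Deligne's theorem [D], they then showed that this covers every finite-dimensional one [EG4].

Much less is known in infinite dimension. By [EG2] and [D], the problem is to describe the twists of algebraic supergroups. Twists have been classified for finite groups and supergroups [Mo, EG1, EG3], for unipotent and connected nilpotent groups [EG5, G1], and recently for certain solvable and reductive groups [G3, G4]. The problem for arbitrary algebraic groups is recorded as open in [G2].

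In this paper we classify all finitely generated cotriangular Hopf algebras over $\C$ of subexponential growth, or equivalently the twists of all affine algebraic supergroups. Theorem \ref{main} puts them in bijection with certain octuples, which in finite dimension are the septuples of [EG3]. An octuple describes a twist in three layers: a twist of a finite extension of a torus, a nilpotent classical $r$-matrix, and a Clifford algebra over the quantization of this $r$-matrix. The last layer replaces the quadratic form of [EG3]. It carries continuous invariants which have no counterpart in finite dimension (Example \ref{exotic}).

The proof goes by reduction modulo $p$. We show that over $\Fp$ every twist lives on a finite supergroup scheme, determine the structure of this scheme for large $p$, and return to characteristic zero. Our treatment of the Frobenius functor follows [EO, CEO]. Twisted group algebras of finite group schemes are used as in [Mo, Sk], and the twisted adjoint action in Lemma \ref{ghost} is due to Gorelik [Go].

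\section{The main theorem}

A \emph{supergroup} is an affine supergroup scheme of finite type. We write $G_0$ for the even subgroup of $G$, $G^0$ for its identity component, and $\g=\g_0\oplus\g_1$ for its Lie superalgebra. In this section the ground field is $\C$.

We use the universal quantization of solutions $r\in\Lambda^2\g_0$ of the classical Yang--Baxter equation $\CYB(r)=0$ ([EK, En]; see also [EG2, Section 5]). It is a series
$$Q(r)=1+r/2+Q_2(r)+Q_3(r)+\cdots$$
such that $Q(\hbar r)$ is a twist for $U(\g_0)[[\hbar]]$. Here $Q_j(r)$ is a fixed linear combination of the tensors obtained by distributing the legs of $r^{\ot j}$ between two factors and multiplying them. The twist equation is a formal consequence of $\CYB(r)=0$, so it holds over any commutative $\C$-algebra.

Call $r$ \emph{nilpotent} if a faithful $G_0$-module admits a $\Z$-grading, as a vector space, in which all components of $r$ have positive degree. The choice of the module does not matter (Proposition \ref{even}). For nilpotent $r$ the series $Q(r)$ terminates on each pair of modules. It is therefore a twist for the smallest closed subgroup $K_r\subset G_0$ with $r\in\Lambda^2\Lie K_r$.

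Let $A_r$ be $\cO(K_r)$ with the product $\sum f_1g_1Q(r)(f_2,g_2)$, on which $K_r$ acts by left translations. For a $K_r$-module $X$, let $t^X$ be its matrix of coefficients, and let $T_X$ be the same matrix regarded over $A_r$. Then $T_X$ is invertible, and the formula $t^X\tri a=T_XaT_X^{-1}$ defines an action of $\cO(K_r)$ on $A_r$.

Let $Y\subset\g_1$ be a $K_r$-submodule with basis $y_j$, and let $\beta:S^2Y\to A_r$ be $K_r$-equivariant. Let $C(r,Y,\beta)$ be the superalgebra generated by $A_r$ and odd elements $\tilde y$, linear in $y\in Y$, with the relations
\begin{equation}\label{cliff}
\tilde y\tilde y'+\tilde y'\tilde y=\beta(y,y'),\qquad
\tilde y\,a=\sum_j(f_j\tri a)\,\tilde y_j\quad(a\in A_r),
\end{equation}
where $g^{-1}y=\sum_j f_j(g)y_j$ for $g\in K_r$.

\begin{Definition}\label{triple}
We call $(r,Y,\beta)$ a \emph{Clifford triple} for $G$ if $r$ is a nilpotent solution of the classical Yang--Baxter equation and:
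\begin{enumerate}
\item[(a)] $[Y,Y]\subset\Lie K_r$, and $[y,y']$ acts on $A_r$ as the commutator with $\beta(y,y')$;
\item[(b)] $C(r,Y,\beta)^{K_r}$ is a simple superalgebra of dimension $2^{\dim Y}$.
\end{enumerate}
\end{Definition}

Fix a $\mathbf Q$-subspace $E\subset\C$ complementary to $2\pi i\mathbf Q$. Call $s\in\Lambda^2\g_0$ \emph{toral} if $s\in\Lambda^2\Lie T$ for a torus $T\subset G_0$ and $s(\mu,\nu)\in E$ for all characters $\mu,\nu$ of $T$. Let $T_s$ be the smallest such torus.

\begin{Definition}
A \emph{cotriangular octuple} is an octuple $(G,z,\Gamma,V,s,r,Y,\beta)$, where $G$ is a supergroup, $z\in G_0$ is an element of order $\le2$ whose conjugation is the parity automorphism, $\Gamma\subset G_0$ is a finite subgroup, $V$ is an irreducible projective representation of $\Gamma$ of dimension $|\Gamma|^{1/2}$, $s$ is a $\Gamma$-invariant toral element, and $(r,Y,\beta)$ is a Clifford triple invariant under $\Gamma$ and $T_s$.
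\end{Definition}

An octuple $\mathcal S$ gives rise to a Hopf algebra as follows. Let $K\subset G$ be the subgroup with even part $K_r$ and odd part $Y$. It acts on $C=C(r,Y,\beta)$, with $y$ acting as the supercommutator with $\tilde y$. We will see that $\Phi_u(X)=(X\ot C)^K$ is a monoidal functor from $\Rep G$ to representations of $L=\Gamma T_s$.

Let $J_V$ be the minimal twist of $\Gamma$ attached to $V$ in [EG1]. Let $\Phi_L$ be the forgetful functor of $\Rep L$ with the monoidal structure $e^{s/2}J_V$. Restrict $\Phi_L\circ\Phi_u$ to the category $\Rep(G,z)$ of representations on which $z$ acts by parity, and forget the grading. Tannakian reconstruction yields a cotriangular Hopf algebra $H(\mathcal S)$.

\begin{Theorem}\label{main}
The assignment $\mathcal S\mapsto H(\mathcal S)$ is a bijection between:
\begin{enumerate}
\item isomorphism classes of cotriangular octuples, and
\item isomorphism classes of finitely generated cotriangular Hopf algebras over $\C$ of subexponential growth.
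\end{enumerate}
\end{Theorem}

\begin{Remark}
If $r=0$ then $A_r=\C$, and $C(r,Y,\beta)$ is the Clifford algebra of the form $\beta$. Conditions (a) and (b) then say that $[Y,Y]=0$ and that $\beta$ is nondegenerate. When $G_0$ is finite we have $r=s=0$, and we recover the septuples of [EG3], with $B=\beta^{-1}$.
\end{Remark}

\begin{Remark}
The map $\beta$ is determined by the bilinear form $\beta(y,y')(1)$, and (a) is a system of linear equations on this form. Condition (b) concerns an algebra of dimension at most $2^{\dim Y}$. We do not know whether, for $r\ne0$, it can always be replaced by the nondegeneracy of a classical bilinear form.
\end{Remark}

Sections 3--7 are devoted to the proof of Theorem \ref{main}.

\section{Fiber functors}

In this section $k$ is $\C$ or $\Fp$ with $p$ odd. The symbol $\dim$ means total dimension, and Koszul signs are omitted. We use freely the description of representations of supergroups by Harish-Chandra pairs [Ma].

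A \emph{fiber functor} for $G$ is an exact faithful monoidal functor $\Phi:\Rep G\to\sVec$ which is the identity on $\sVec$ and satisfies $\dim\Phi(X)=\dim X$. It need not be symmetric. For even $G$, fiber functors which preserve parity correspond to gauge classes of twists [EG2, Section 4].

The functor $\Phi$ determines a cotriangular Hopf superalgebra $(H,R)$ with $\Comod H=\Rep G$. It also determines a \emph{Galois superalgebra} $A$ (see [Sch]). This is a $G$-algebra with $\Phi(X)=(X\ot A)^G$, for which multiplication $\Phi(X)\ot A\to X\ot A$ is bijective. We regard this bijection as an invertible matrix $T_X$ over $A$. The entries of these matrices span $A$, and
$$T_XT_{X'}=T_{X'}T_XR_{X,X'}.$$

The functionals $R(h,\cdot)\in H^*$ are called \emph{slices}. We call $\Phi$ \emph{minimal} if $R$ is nondegenerate. In that case subobjects and morphisms are exactly the graded subspaces and even linear maps compatible with the slices.

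The \emph{Drinfeld element} $u$ is given by the scalar matrices
$$(u_X)_{nm}=\sum_j(T_X)_{jm}(T_X^{-1})_{nj}.$$
It is a monoidal automorphism of $\Phi$, and its supertrace on $\Phi(X)$ is the superdimension of $X$. It measures the failure of $\Phi$ to preserve the pivotal structure, so it is multiplicative under composition of functors.

The formula $t^X\tri a=T_XaT_X^{-1}$ makes $A$ an $\cO(G)$-module algebra (the Miyashita--Ulbrich action). This action is characterized by the rule
\begin{equation}\label{rule}
ba=\sum_j(f_j\tri a)\,b_j,\qquad\text{where } g^{-1}b=\sum_j f_j(g)b_j .
\end{equation}
Let $\vartheta_X$ be the action of $t^X\in\End(X)\ot\cO(G)$ on $X\ot A$. Direct substitution gives
$$\vartheta_X(T_{X'}T_X)=T_{X'}T_X\,R_{X,X'}(u_X\ot1).$$
We call $\Phi$ \emph{unipotent} if all $\vartheta_X$ are locally unipotent, or equivalently if all the operators $R_{X,X'}(u_X\ot1)$ are unipotent. Then $u$ is unipotent as well. These operators are built from the symmetry of $\sVec$ and the images under $\Phi$ of braidings and duality maps.

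\begin{Lemma}\label{growth}
Let $\Phi$ be any exact faithful monoidal functor $\Rep G\to\sVec$. Suppose that the dimension of $\Phi$ on the simple subquotients of $X^{\ot N}$ grows subexponentially in $N$. (This holds if $H$ has subexponential growth.) Then $\dim\Phi(X)=\dim X$.
\end{Lemma}

\begin{proof}
The dimensions of these subquotients themselves grow polynomially, since $\cO(G)$ has polynomial growth. Hence both numbers equal $\lim \mathrm{length}(X^{\ot N})^{1/N}$.
\end{proof}

From now on $W$ denotes a self-dual object which contains the unit as a summand and whose coefficients generate $H$.

\begin{Proposition}\label{finite}
Let $H$ be a cotriangular Hopf superalgebra over $\Fp$ of subexponential growth, with $W$ as above and $p>2\dim W$. Suppose that the cyclic permutation of $W^{\ot p}$ defined by the braiding has only Jordan blocks of sizes $1$, $p-1$, $p$. Then $\Comod H\cong\Rep G$ for a supergroup $G$. If $R$ is nondegenerate, then $G$ is finite.
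\end{Proposition}

\begin{proof}
Let $\Fr_i$, $1\le i<p$, be the components of the Frobenius functor [EO]. They are exact in the middle, and $\dim\Fr_i(X)$ is the number of blocks of size $i$ in $X^{\ot p}$. So $t(X)=\sum_i\dim\Fr_i(X)$ is subadditive on exact sequences. Also $t(X\ot X')\ge t(X)t(X')$, because a tensor product of non-free blocks has dimension prime to $p$.

Every simple subquotient $Z$ of $X^{\ot N}$ has $t(Z)\le(\dim Z)^p$, which is subexponential in $N$. Hence $t(X)^N\le(\dim X)^Ne^{o(N)}$, so $t(X)\le\dim X$.

Let $a$ and $b$ be the numbers of blocks of sizes $1$ and $p-1$ in $W^{\ot p}$. Then $a-b\equiv\dim W\pmod p$ and $a+b\le\dim W$. Thus $a=\dim W$ and $b=0$. The equality $t(X)=\dim X$ passes to sums, tensor products and subquotients, so it holds for all $X$. Therefore the functors $\Fr_i$ are exact.

By [CEO, Theorem 1.1], a Frobenius exact symmetric tensor category of moderate growth has a symmetric tensor functor to $\mathrm{Ver}_p$. The only simple objects of $\mathrm{Ver}_p$ killed by all $\Fr_i$ with $i\ne1$ are those of $\sVec$ [O]. So the image of $W$ lies in $\sVec$, and $\Comod H\cong\Rep G$.

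Suppose that $R$ is nondegenerate. Then $H$ is determined by $R_{W,W}$ and the self-duality of $W$, so it is defined over a finite field $\mathbf F_q$. The iterates $\Fr_1^j(W)$ are defined over $\mathbf F_q$ and all have the same dimension. They are modules over the algebra of slices, which is finitely generated. So two of them are isomorphic as modules, and hence as comodules.

In $\Rep G$ these objects are the Frobenius twists of $W$. Thus there are $j<l$ and an invertible matrix $x$ with $g^{(p^l)}=xg^{(p^j)}x^{-1}$ for all $g\in G(k)\subset\GL(W)$, where the superscript is applied entrywise. The equation $h^{(p^{l-j})}=xhx^{-1}$ defines an \'etale scheme. So $G(k)$ is finite, and $G$ is finite.
\end{proof}

The next proposition extends the notion of support from [G1]. In characteristic $p$ we assume that $p>2\dim W$.

\begin{Proposition}\label{support}
Every fiber functor for $G$ is the composite of restriction to a subgroup $K$, its \emph{support}, with a minimal fiber functor for $K$. An isomorphism between two such composites is given by an element of $G(k)$ conjugating the supports and an isomorphism of the minimal functors. This pair is unique up to $K(k)$. In characteristic $p$ the support is finite.
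\end{Proposition}

\begin{proof}
Let $H'$ be the quotient of $H$ by the radical of $R$. The category $\Comod H'$ has a symmetric fiber functor $\omega$, by [D] or by Proposition \ref{finite}. (The latter applies because $\Phi$ preserves Jordan types.) The composite of $\omega$ with $\Rep G\to\Comod H'$ is isomorphic to the forgetful functor. This identifies $K=\mathrm{Aut}^{\ot}(\omega)$ with a subgroup of $G$, and Lemma \ref{growth} shows that dimensions are preserved. The remaining claims follow from the uniqueness of symmetric fiber functors and from Proposition \ref{finite}.
\end{proof}

\begin{Lemma}\label{galois}
Let $A$ be the Galois superalgebra of a fiber functor $\Phi$ for $K$.
\begin{enumerate}
\item $A$ has no nontrivial $K$-stable left ideals, and no nonzero $K$-stable nilpotent subspaces.
\item $\Phi$ is minimal if and only if $A$ is simple. In this case $A$ is central.
\item Let $K/N$ be finite. The centralizer $A'$ of $A^N$ is the annihilator, under $\tri$, of the ideal of $N$. If $A^N$ is simple, then $A=A'\ot A^N$, and $A'$ is a Galois superalgebra for $N$ whose action $\tri$ is the restriction of that of $A$.
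\end{enumerate}
\end{Lemma}

\begin{proof}
Every element of $A$ has the form $\xi T_Xw$ with $\xi\in X^*$ and $w\in\Phi(X)$.

1. Suppose that a $K$-stable left ideal contains such an element. Passing to a quotient of $X$, we may assume that $\xi$ generates $X^*$. Then the ideal contains the entries of $T_Xw$, and hence those of $w$. If $M\ne0$ is a $K$-stable subspace, then $AM=A$, so $AM^j=A$ for all $j$.

2. We have $T_{X'}^{-1}T_XT_{X'}=T_XR_{X,X'}$. So an ideal containing $\xi T_Xw$ contains $\xi T_Xw'$ whenever $w'$ is obtained from $w$ by slices. If $\Phi$ is minimal, these $w'$ fill $\Phi(Z)$ for a subobject $Z\subset X$. The ideal then contains the row $\xi T_Z$, and hence contains $1$. The same formula shows that central elements are $H$-coinvariant, so they are scalars. If $\Phi$ is not minimal, the Galois superalgebra of its support is a proper quotient of $A$.

3. The first claim follows from (\ref{rule}) and the invertibility of the $T_X$. Coinduction is a monoidal equivalence from $\Rep N$ to the category of $\cO(K/N)$-modules in $\Rep K$. Hence $X\mapsto(X\ot A)^N=\Phi(\mathrm{Coind}\,X)$ is an exact monoidal functor to bimodules over $A^N=\Phi(\cO(K/N))$. If $A^N$ is simple, then $A=A'\ot A^N$, and this functor is $(X\ot A')^N\ot A^N$. So $X\mapsto(X\ot A')^N$ is a fiber functor. The last claim follows from (\ref{rule}).
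\end{proof}

\section{Finite supergroup schemes}

In this section $k=\Fp$, $K$ is a finite supergroup with a faithful representation of dimension $n$, and $\Phi$ is a minimal fiber functor for $K$. Thus $A$ is a central simple superalgebra. The Galois property gives $A\#k[K]\cong\End(A)$, where $k[K]=\cO(K)^*$.

Each $g\in K(k)$ acts on $A$ as conjugation by a homogeneous unit $a_g$, and $f\tri a_g=f(g)a_g$. So the eigenvalues of $\vartheta_X$ are exactly the eigenvalues of elements of $K(k)$ on $X$. In particular, \emph{$\Phi$ is unipotent if and only if $K(k)$ is a $p$-group.}

Let $N\supset K^0$ be a normal subgroup such that $N(k)$ is a $p$-group. By the Skolem--Noether theorem, the coaction $A\to A\ot\cO(N)$ is conjugation by a unit. This unit can be chosen even, since $N(k)$ has no character of order $2$. We obtain $\pi:k[N]\to A$ with $\pi(1)=1$ and
$$h\cdot a=\sum\pi(h_1)a\pi^{-1}(h_2).$$
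The map $\pi$ is injective, because $A\#k[N]$ acts faithfully on $A$. Its image $A_N$ is a $K$-stable twisted group algebra of $N$, with centralizer $A^N$. Put $A_{N_0}=\pi(k[N_0])$. This algebra is purely even.

\begin{Lemma}\label{ghost}
The superalgebra $A_N$ is semisimple. The group $K(k)$ permutes its blocks transitively, and their number $m$ is a power of $p$. If $m=1$, then $A_{N_0}$ is simple.
\end{Lemma}

\begin{proof}
The radical of $A_N$ is stable under $N$ and $K(k)$, so it vanishes by Lemma \ref{galois}. Transitivity follows from $A^K=k$.

For $y$ in the odd part $Y$ of $\Lie K$, put $\tilde y=\pi(y)$ and
$$y\circ a=\tilde ya+(-1)^{|a|}a\tilde y .$$
Then $y\circ(y\circ a)=[\tilde y^2,a]$. Together with the given action of $N_0$, this defines a new $N$-module structure on $A_N$. Its even invariant functionals are the even functionals $\tau$ with $\tau(ab)=\tau(ba)$, without signs. They form a space of dimension $m$, spanned by the traces of the simple modules.

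We claim that $\mathrm{Ind}_{N_0}^NA_{N_0}\to A_N$ is an isomorphism. Filter both sides by the number of odd generators. Both associated graded spaces are $\Lambda Y\ot k[N_0]$. The induced map is the action of $\Lambda(1+t^Y)\in\End(\Lambda Y)\ot\cO(N_0)$, because moving $\tilde y$ past $\pi(h)$ replaces $y$ by its translate under $h$. The matrix $1+t^Y$ is invertible, since $N(k)$ consists of unipotent elements. This proves the claim.

By Frobenius reciprocity, restriction identifies the above space of traces with the space of all traces on $A_{N_0}$. So every trace on $A_{N_0}$ kills the radical, and $A_{N_0}$ has exactly $m$ simple modules. The $K(k)$-invariant traces form a line, so $K(k)$ permutes these modules transitively. Hence $\dim A_{N_0}=m\,dd'$, where $d$ and $d'$ are the dimensions of a simple module and of its projective cover. But $\dim A_{N_0}$ is a power of $p$, so $m$ is too.

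If $m=1$, then $A_{N_0}$ is a matrix algebra over a local algebra $D$. We get $\mathrm{Rad}\,D\subset[D,D]\subset(\mathrm{Rad}\,D)^2$, so $D=k$.
\end{proof}

\begin{Proposition}\label{charp}
There is a constant $c(n)$ such that the following hold for $p>c(n)$.
\begin{enumerate}
\item $K(k)$ has a normal Sylow $p$-subgroup $P$. Put $K_u=K^0P$ and $L=K/K_u$. The simple $L$-modules have dimension at most $c(n)$.
\item $A_{K_u}$ and $A_{(K_u)_0}$ are simple.
\item There is a canonical decomposition $\Phi=\Phi_L\circ\Phi_u$. Here $\Phi_u$ is a unipotent fiber functor with a faithful action of $L$, and $\Phi_L$ is a minimal fiber functor for $L$.
\item $u^2$ is unipotent. If $u$ is unipotent, then $\Phi_L$ preserves parity and has Drinfeld element $1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $N$ be as in Lemma \ref{ghost}. The centralizer $A^N$ of $A_N$ is semisimple with $m$ blocks, and it is a Galois superalgebra for the finite group $K/N$. A block $D$ is a simple Galois superalgebra for its stabilizer $\Gamma'$, which has index $m$.

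The algebra $D$ is a twisted group algebra of $\Gamma'$, so it is free over $k[P']$ for a Sylow $p$-subgroup $P'$ of $\Gamma'$. The module $D\ot_{k[P']}k$ has dimension prime to $p$. It is projective over $D$, and hence free over $k[P']$. Therefore $P'=1$.

Taking $N=K^0$, we see that $K(k)$ has a subgroup of order prime to $p$ whose index is a power of $p$. The same then holds for each composition factor. By [LP, Theorem 0.2], there are normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ of $K(k)$ such that:
\begin{itemize}
\item the index of $\Gamma_1$ is bounded in terms of $n$;
\item $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $p$;
\item $\Gamma_2/\Gamma_3$ is abelian of order prime to $p$, and $\Gamma_3$ is a $p$-group.
\end{itemize}
For $p>11$, a simple group of Lie type in characteristic $p$ has no proper subgroup of $p$-power index [Gu]. So $\Gamma_1=\Gamma_2$, which proves part 1.

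Now take $N=K_u$. Then $m$ is a power of $p$ dividing $|L|$, so $m=1$. This proves part 2.

It follows that $A=A_{K_u}\ot A^{K_u}$. Both factors are simple Galois superalgebras, for $K_u$ and $L$ respectively (Lemma \ref{galois}). Part 3 follows, with $\Phi_u(X)=(X\ot A_{K_u})^{K_u}$ and $\Phi_L(Z)=(Z\ot A^{K_u})^L$.

Finally, $A^{K_u}$ has dimension prime to $p$, so it has an ordinary trace $\tau$ with $\tau(1)=1$. Applying $\tau$ to the formula for the Drinfeld element of $\Phi_L$, we find that on $\Phi_L(Z)$, for even $Z$, it is the parity operator. The Drinfeld element of $\Phi_u$ is unipotent and commutes with $L$. This gives part 4.
\end{proof}

\section{Reduction modulo $p$ and the Jordan decomposition}

Let $\Phi$ be a fiber functor over $\C$. The algebra $H$ is a quotient of the free superalgebra $\mathcal F$ on the coefficients of $W$. The form $R$ lifts to a skew pairing on $\mathcal F$, determined by the matrix $R_{W,W}$.

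Let $S\subset\C$ be a finitely generated ring containing the entries of this matrix and of the duality maps of $\Phi(W)$. By [Ca], there are embeddings $S\to\Z_p$, for arbitrarily large $p$, which make any prescribed finite set of nonzero elements invertible. We speak of a \emph{general reduction} when $S$, this finite set and $p$ are large enough.

Let $H_p$ be the quotient of $\mathcal F$ over $\Fp$ by the annihilator of the algebra generated by the slices. Every relation of $H$ with coefficients in $S$ holds in $H_p$, so $H_p$ is a cotriangular Hopf superalgebra. The dimension of the span of the words of length $\le N$ in $H_p$ is the rank of a matrix with entries in $S$. It is at most the rank over $\C$, so $H_p$ has polynomial growth.

The indecomposable $\Z_p[\Z/p]$-lattices reduce to Jordan blocks of sizes $1$, $p-1$, $p$ [CR, \S34]. So Proposition \ref{finite} applies, and we obtain a minimal fiber functor $\Phi_p$ for a finite supergroup $K_p$. Two consequences are immediate. If $\Phi$ is unipotent, then so is $\Phi_p$. By Proposition \ref{charp}, \emph{$u^2$ is unipotent for every fiber functor over $\C$.}

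Suppose that $\Phi$ is minimal for $K$. Any finite diagram in $\Rep K$ has a general reduction, denoted by a bar, with the same ranks of morphisms and the same even and odd dimensions. By the density theorem, applied to the slices and the parity operator, finitely many distinct simple objects remain simple and distinct. Moreover,
\begin{equation}\label{lie}
\Lie K_p\subset\overline{\Lie K}.
\end{equation}
Indeed, $K$ is the stabilizer in $\GL(W)$ of a subspace $Z$ of a sum $X$ of tensor powers of $W$. Then $\Lie K$ is the kernel of the morphism $W\ot W^*\to Z^*\ot X/Z$, and $K_p$ stabilizes $\overline Z$.

\begin{Lemma}\label{reductive}
If $\Phi$ is minimal for an even reductive group $K$, then for a general reduction $K_p$ is a finite group of order prime to $p$.
\end{Lemma}

\begin{proof}
Write $\Lie K=\mathfrak z\oplus\bigoplus_i\mathfrak s_i$, where $\mathfrak z$ is the center and the $\mathfrak s_i$ are minimal $K$-stable semisimple ideals. Each $\mathfrak s_i$ is a simple $K$-module of multiplicity one. By (\ref{lie}), $K_p$ is even, and $\Lie K_p$ either lies in $\overline{\mathfrak z}$ or contains some $\mathfrak s=\overline{\mathfrak s}_i$.

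In the second case, let $x_a,x^a$ be dual bases of $\mathfrak s$ for the Killing form, and put
$$\varphi(x)=\sum_a\big[\pi(x_a),\pi([x^a,x])\big].$$
This map is $K_p$-equivariant, and $\varphi(x)-\pi(x)$ is a scalar. So $\sum_a\varphi(x_a)\varphi(x^a)$ is invariant, and hence is a scalar. This contradicts the PBW theorem for the twisted group algebra $A_{K_p^0}$.

Thus $\Lie K_p\subset\overline{\mathfrak z}$. The space $\mathfrak z$ generates a commutative subalgebra of $\End W$ with nondegenerate trace form, and this persists under a general reduction. So $\Lie K_p$ is diagonalizable. Hence $K_p^0$ contains no $\alpha_p$, and it is diagonalizable [DG, IV.3.3.7].

Since $p>\dim W$, the group $P$ of Proposition \ref{charp} fixes the weights of $K_p^0$. So $P$ is a normal subgroup scheme of $K_p$. It is trivial because $\overline W$ is semisimple.

The simple algebra $A_{K_p^0}$ is now spanned by units which are homogeneous for the character group of $K_p^0$. These units commute up to roots of unity of $p$-power order, that is, they commute. Hence $K_p^0=1$.
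\end{proof}

A \emph{Jordan decomposition} of a fiber functor $\Phi$ over $\C$ is an isomorphism $\Phi\cong\Phi_L\circ\Phi_u$ of the following kind:
\begin{itemize}
\item $L$ is an algebraic group such that $L^0$ is a torus;
\item $\Phi_u$ is a unipotent fiber functor with a faithful algebraic action of $L$ by monoidal automorphisms;
\item $\Phi_L$ is given by a minimal twist of $L$.
\end{itemize}
Such a decomposition gives a quotient Hopf superalgebra $H_s$ of $H$ with a new, nondegenerate cotriangular form $R_s$. It is determined up to isomorphism by $R_s$, regarded as a skew pairing on $H$, because $\Rep L=\Comod H_s$ as symmetric categories.

\begin{Proposition}\label{jordan}
A fiber functor over $\C$ with unipotent Drinfeld element has a Jordan decomposition, and it is unique up to isomorphism.
\end{Proposition}

\begin{proof}
\emph{Existence.} We may assume that $\Phi$ is minimal, so that $H$ is defined over the fraction field $k_0$ of $S$. Enumerate the nonzero elements of $k_0$. Choose embeddings $k_0\to\mathbf Q_{p_i}$, with $p_i\to\infty$, such that the $i$-th one makes $S$ integral and the first $i$ elements units.

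Proposition \ref{charp} gives a skew pairing $R_{s,i}$ on each $H_{p_i}$. A nonprincipal ultraproduct of the fields $\overline{\mathbf F}_{p_i}$ is isomorphic to $\C$ over $k_0$. So the matrices of the $R_{s,i}$ on $W\ot W$ define a complex matrix, and hence a skew pairing $R_s$ on $\mathcal F$.

Each of the following properties consists of countably many first-order conditions on this matrix. They hold for the $R_{s,i}$, and therefore for $R_s$.
\begin{enumerate}
\item[(i)] $R_s$ descends to $H$, and it makes the quotient $H_s$ of $H$ by its radical cotriangular, with Drinfeld element $1$.
\item[(ii)] The slices of $R_s$ preserve parity, and on $\Phi(W)$ they generate an algebra with nondegenerate trace form.
\item[(iii)] On each $\Phi(W)^{\ot N}$ they generate an algebra satisfying the standard identity of degree $2c(n)$, where $n=\dim W$.
\item[(iv)] The operators $R_{X,X'}(u_X\ot1)$, for tensor powers $X,X'$ of $W$, become unipotent when the symmetry of $\sVec$ in their definition is replaced by the braiding of $R_s$.
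\end{enumerate}
By [D], $\Comod H_s=\Rep L$ for a supergroup $L$. By (iii), the simple comodules have bounded dimension, so Lemma \ref{growth} applies. By (i) and (ii), the even and odd parts of $\Phi(W)$ are semisimple objects of $\Rep L$ of pure parity. So $L$ is even and reductive. Since its simple modules have bounded dimension, $L^0$ is a torus. The functor $\Phi_u:\Comod H\to\Comod H_s=\Rep L$ is unipotent by (iv).

\emph{Uniqueness.} Given a decomposition, repeat the construction of $H_p$ using the slices of both $R$ and $R_s$. Proposition \ref{finite} gives a supergroup $G_p$ and a decomposition $\Phi_p=\Phi_{L_p}\circ\Phi_{u,p}$ of fiber functors for $G_p$. By Lemma \ref{reductive}, $L_p$ is a finite group of order prime to $p$. The functor $\Phi_{u,p}$ is unipotent, so its support $N$ is finite and $N(k)$ is a $p$-group. Let $A'$ be its Galois superalgebra for $N$.

By Proposition \ref{support}, the action of $L_p$ comes from an extension $\tilde K$ of $L_p$ by $N$, which acts on $A'$ and maps to $G_p$. The kernel of $\tilde K\to G_p$ embeds both in $L_p$ and in the group of $N$-equivariant automorphisms of $A'$. The latter is a $p$-group, since each of its elements is conjugation by a semi-invariant of $N$. So $\tilde K\subset G_p$.

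The tensor product of $A'$ with the Galois algebra of $\Phi_{L_p}$ is a simple Galois superalgebra for $\tilde K$, and it defines $\Phi_p$. Hence $\tilde K$ is the support of $\Phi_p$, we have $N=\tilde K_u$, and our decomposition is the canonical one of Proposition \ref{charp}. So the general reductions of $R_s$ are determined by $R$, and therefore so is $R_s$.
\end{proof}

\section{The two factors}

We now classify the factors of the Jordan decomposition. The ground field is $\C$.

\begin{Proposition}\label{toral}
Let $L$ be an algebraic group such that $T=L^0$ is a torus. The assignment $(\Gamma,V,s)\mapsto e^{s/2}J_V$ is a bijection from conjugacy classes of triples as in Section 2 with $\Gamma T_s=L$ to gauge classes of minimal twists of $L$.
\end{Proposition}

\begin{proof}
Let $J$ be a minimal twist, and grade its Galois algebra $A=\bigoplus A_\mu$ by the character lattice $M$ of $T$. The algebra $A_0$ is finite-dimensional, and it is semisimple by Lemma \ref{galois}. By the Galois property each $A_\mu$ is an invertible $A_0$-bimodule. The Picard group of $A_0$ is finite. So for $\mu$ in a sublattice $mM$ there is a unit $a_\mu\in A_\mu$ centralizing $A_0$, and it is unique up to the center of $A_0$.

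The commutator $\theta(\mu,\nu)$ of $a_\mu$ and $a_\nu$ does not depend on these choices. Each $A_\eta$ induces a graded automorphism $\sigma$ of the centralizer of $A_0$, defined by $xa=\sigma(a)x$ for $x\in A_\eta$. This automorphism fixes $\theta(\mu,\nu)$. So $\theta(\mu,\nu)$ is central in $A$, and $\theta$ is an $L$-invariant alternating bicharacter of $mM$.

Write $\theta=\theta'e^s$, where $\theta'$ has finite order and $s$ takes values in $E$. Then $s\in(\Lambda^2\Lie T)^L$. Passing from $J$ to $J'=e^{-s/2}J$ replaces $\theta$ by $\theta'$. So the Galois algebra of $J'$ is a finite module over a commutative subalgebra, and it satisfies a polynomial identity.

The Galois algebra of the support $\Gamma$ of $J'$ is a central simple quotient of this algebra. By Kaplansky's theorem it is finite-dimensional, so $\Gamma$ is finite. By [EG1], $J'$ is gauge equivalent to $J_V$ for a unique $V$. Hence $J$ is gauge equivalent to $e^{s/2}J_V$, and $L=\Gamma T_s$ by minimality.

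Conversely, let $J=e^{s/2}J_V$ with $L=\Gamma T_s$. The Galois algebra of $J_V$ on $L$ has the central subalgebra $\cO(L/\Gamma)$, which contains units $a_\mu$ for all $\mu\in|\Gamma|M$. In the Galois algebra of $J$, conjugation by $a_\mu$ multiplies $A_\nu$ by $e^{s(\mu,\nu)}$. These characters separate the $\nu$, because $T=T_s$ and $E\cap2\pi i\mathbf Q=0$. So every ideal is graded, and the support $L'$ of $J$ contains $T$.

The construction of the first part, applied on $L'$, returns $s$. So $J_V=e^{-s/2}J$ is supported in $L'$, and $L'$ contains a conjugate of $\Gamma$. Thus $L'=L$, and $J$ determines $(\Gamma,V,s)$ up to conjugation.
\end{proof}

\begin{Proposition}\label{even}
Let $G$ be an even algebraic group. Every unipotent fiber functor for $G$ is given by $Q(r)$ for a nilpotent solution $r$, and conversely. Its support is $K_r$. The isomorphisms from $Q(r)$ to $Q(r')$ are exactly the elements $g\in G$ with $gr=r'$.
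\end{Proposition}

\begin{proof}
Let $\Phi$ be unipotent. Since $u$ is unipotent, $\Phi$ preserves superdimensions, and hence parity.

We first show that $1$ lies in the closure of the conjugacy class of $R_{X,X}$, for any $X$. We use induction on the dimension of the support $K$. If $K$ is reductive, then $K_p$ is trivial by Lemma \ref{reductive} and unipotence, so $R=1$. Otherwise, degenerate $R_{X,X}$ along a composition series of the $K$-module $X$. The limit is the $R$-matrix of the restriction of $\Phi$ to representations of the reductive quotient of $K$, and the induction hypothesis applies. By the Hilbert--Mumford criterion, $R_{X,X}-1$ has positive degree for some grading.

If $r$ is nilpotent on one faithful module, then $Q(\hbar r)$ is unipotent for all $\hbar$, because $R-1$ and $u-1$ have positive degree on its tensor powers. Applying the previous paragraph and letting $\hbar\to0$, we see that $r$ is nilpotent on every module.

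Write $Q(r)_{21}^{-1}Q(r)=1+r+R_2(r)+\cdots$, and regard the right side as a function $R(r)$ of an arbitrary $r\in\End(W)^{\ot2}$. This series has a formal inverse of the same kind (compare [EK]). Both series are $\GL(W)$-equivariant, and both terminate when $r$, respectively $R-1$, has positive degree. They preserve $D\ot D$ for every subalgebra $D\subset\End(W)$. Hence $R_{W,W}=R(r)$ for a unique nilpotent tensor $r$.

Let $a$ and $b$ be the lowest degrees occurring in $r+r_{21}$ and $\CYB(r)$. As polynomials in $r$, the homogeneous components of $R(r)R(r)_{21}-1$ and of the Yang--Baxter defect of $R(r)$ lie in the ideal generated by the coordinates of these two tensors. Their first terms are $r+r_{21}$ and $\CYB(r)$ respectively. Both expressions vanish at our $r$, so
$$a\ge\min(a+1,b),\qquad b\ge\min(a+2,b+1).$$
Thus $a=b=\infty$, and $r$ is a skew-symmetric solution.

By the inverse series, a subspace of a $K_r$-module which is stable under the slices of $R(r)$ is stable under $K_r$. So $K_r$ is the support of $Q(r)$. By Schur--Weyl duality, a fiber functor for $\GL(W)$ is determined by $R_{W,W}$. Hence $\Phi$ and $Q(r)$ are isomorphic on $\Rep\GL(W)$. By Proposition \ref{support}, after a conjugation we have $K_r\subset G$, and they are isomorphic on $\Rep G$.

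Finally, an isomorphism from $Q(r)$ to $Q(r')$ acts on $W$ by some $g\in\GL(W)$ carrying $R(r)$ to $R(r')$. So $gr=r'$, and the isomorphism coincides with $g$ on all of $\Rep\GL(W)$. Since it is natural on $\Rep G$, we have $g\in G$.
\end{proof}

\begin{Proposition}\label{super}
Let $G$ be a supergroup. For every Clifford triple $\mathcal T=(r,Y,\beta)$, the functor $\Phi_{\mathcal T}(X)=(X\ot C(r,Y,\beta))^K$ is a unipotent fiber functor with support $K$. Every unipotent fiber functor has this form. The isomorphisms $\Phi_{\mathcal T}\to\Phi_{\mathcal T'}$ are exactly the elements $g\in G_0$ with $g\mathcal T=\mathcal T'$.
\end{Proposition}

\begin{proof}
Put $d=\dim Y$ and $\Lambda=\cO(K/K_0)$, so that $\dim\Lambda=2^d$.

\emph{From a triple to a functor.} Let $C=C(r,Y,\beta)$ and $B=C^{K_r}$. If $x\in\Lie K_r$ acts on $A_r$ as the commutator with $a$, then $t^X\tri a=a+x|_X$. So (\ref{cliff}) gives $[a,\tilde y]=\widetilde{[x,y]}$. Hence $[y,y']$ acts on all of $C$ as the commutator with $\beta(y,y')$, and $C$ is a $K$-algebra.

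The rule (\ref{rule}) for the group $K_r$ holds for $a\in A_r$ and all $b\in C$, since it is multiplicative in $b$. So $B$ commutes with $A_r$. By Galois descent, $C=A_r\ot B$. Thus $C$ is central simple.

Let $w\in\Phi_{\mathcal T}(X)$. Then
\begin{equation}\label{move}
wa=(t^X\tri a)w\quad(a\in A_r),\qquad w\tilde y=(\tilde y+y|_X)w .
\end{equation}
So the kernel of $\Phi_{\mathcal T}(X)\ot C\to X\ot C$ is a $C$-sub-bimodule. Since $C$ is central simple, the kernel has the form $Z\ot C$, and hence it is zero. Taking $K_r$-invariants gives $\dim\Phi_{\mathcal T}(X)\le\dim X$.

Equality holds for $X\ot\Lambda$, because $\Phi_{\mathcal T}(X\ot\Lambda)=(X\ot C)^{K_r}$ has dimension $2^d\dim X$. Since $\Phi_{\mathcal T}$ is left exact and $X\subset X\ot\Lambda$, equality holds for $X$ as well. The above map is then bijective on $K_r$-invariants, and hence bijective.

So $C$ is a Galois superalgebra for $K$, and $\Phi_{\mathcal T}$ is minimal by Lemma \ref{galois}. By (\ref{move}), the filtration of $C$ by the number of odd generators is a filtration by $\cO(K)$-submodules. Its quotients are sums of copies of $A_r$. So $\Phi_{\mathcal T}$ is unipotent.

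\emph{From a functor to a triple.} Let $\Phi$ be unipotent and minimal for $K$, with Galois superalgebra $A$. Let $Y$ be the odd part of $\Lie K$. We first show that $B=A^{K_0}=\Phi(\Lambda)$ is simple.

The commutative algebra $\Lambda$ has no nontrivial ideals in $\Rep K$. By the density theorem this persists under a general reduction, so $\overline\Lambda=\cO(K_p/K')$ for a subgroup $K'$. Since $\Phi_p$ is unipotent, $(K_p)_0$ has $p$-power order. By (\ref{lie}), the odd dimension of $K_p$ is at most $d$. As $\dim\overline\Lambda=2^d$, it follows that $K'=(K_p)_0$.

So the reduction of $B$ is the centralizer of $A_{(K_p)_0}$, which is central simple by Proposition \ref{charp}. Hence $B\ot B^{\rm op}\to\End(B)$ is bijective, and $B$ is simple.

By Lemma \ref{galois}, $A=A'\ot B$, where $A'$ is a simple Galois superalgebra for $K_0$. It is an $\cO(K)$-submodule of $A$, so its fiber functor is unipotent. By Proposition \ref{even}, $A'\cong A_r$ and $K_0=K_r$ for a nilpotent solution $r$. In particular $A'$ is even.

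Let $y\in Y$. Since $B$ is separable, the derivation $y$ agrees on $B$ with the supercommutator with an odd element $\tilde y\in A$. The difference of these two derivations kills $B$, so it preserves $A'$. Being odd, it vanishes on $A'$. Thus $y$ is inner. The element $\tilde y$ is unique because $A$ is central, so it depends $K_0$-equivariantly on $y$.

The element $\beta(y,y')=\tilde y\tilde y'+\tilde y'\tilde y$ implements $[y,y']$. It therefore centralizes $B$, and lies in $A_r$. This proves condition (a). By (\ref{rule}) we obtain a homomorphism $C(r,Y,\beta)\to A$.

The ordered monomials $\tilde y_I$ are linearly independent over $A_r$. To see this, note that $f\tri\tilde y=f(1)\tilde y+y(f)$, and that the odd ideal $\mathfrak j\subset\cO(K)$ kills $A_r$. Given a relation $\sum a_I\tilde y_I=0$, choose $I$ of maximal size with $a_I\ne0$. Since $\cO(K)\cong\cO(K_0)\ot\Lambda Y^*$, a suitable element of $\mathfrak j^{|I|}$ sends the left side to $a_I$, a contradiction.

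So $C(r,Y,\beta)\to A$ is injective, and the source has a $2^d$-dimensional space of $K_0$-invariants. By Galois descent the map is bijective. This proves condition (b), and $\Phi\cong\Phi_{\mathcal T}$.

\emph{Isomorphisms.} By Proposition \ref{support}, after applying an element of $G_0$ an isomorphism $\Phi_{\mathcal T}\to\Phi_{\mathcal T'}$ becomes an isomorphism of Galois superalgebras for the same $K$. It preserves $B$ and its centralizer, so it restricts to an isomorphism $A_r\to A_{r'}$. By Proposition \ref{even}, after applying an element of $K_0$ this restriction is the identity. The isomorphism then fixes each $\tilde y$, by uniqueness. So $\mathcal T=\mathcal T'$ and the isomorphism is the identity.

If $g\in G_0$ fixes $\mathcal T$ and acts trivially on $\Phi_{\mathcal T}$, then $g\in K_0$ by Proposition \ref{support}. Hence $g=1$ by Proposition \ref{even}.
\end{proof}

\section{Proof of the main theorem}

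Let $H$ be a finitely generated cotriangular Hopf algebra of subexponential growth. By [D], its category of comodules is $\Rep(G,z)$, for a pair $(G,z)$ which is unique up to isomorphism. By Lemma \ref{growth}, the forgetful functor preserves dimensions. It extends to a fiber functor on $\Rep G=\Rep(G,z)\boxtimes\sVec$.

We saw in Section 5 that $u^2$ is unipotent. So the semisimple part of $u$ is a monoidal involution. Grading the forgetful functor by this involution gives a fiber functor $\Phi$ for $G$ with unipotent Drinfeld element, and no other grading has this property.

Conversely, such a $\Phi$, restricted to $\Rep(G,z)$, defines a finitely generated cotriangular Hopf algebra of polynomial growth. Thus the Hopf algebras in the theorem correspond bijectively to isomorphism classes of triples $(G,z,\Phi)$ with $u$ unipotent.

By Proposition \ref{jordan}, $\Phi$ determines its Jordan decomposition $(\Phi_u,L,\Phi_L)$ up to isomorphism. By Proposition \ref{super}, $\Phi_u\cong\Phi_{\mathcal T}$ for a Clifford triple $\mathcal T$, which is unique up to $G_0$. The same proposition identifies the automorphism group of $\Phi_{\mathcal T}$ with the stabilizer of $\mathcal T$ in $G_0$, so $L$ is a subgroup of this stabilizer. By Proposition \ref{toral}, $(L,\Phi_L)$ amounts to a triple $(\Gamma,V,s)$ with $\Gamma T_s=L$, up to conjugation by $L$. This conjugation fixes $\mathcal T$.

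So $H\cong H(\mathcal S)$ for an octuple $\mathcal S$, unique up to isomorphism. Finally, for any octuple the functor $\Phi_L\circ\Phi_u$ has unipotent Drinfeld element, because $J_V$ and $e^{s/2}$ have Drinfeld element $1$. Hence every octuple occurs. \qed

\section{Minimal twists of supergroups}

We apply Theorem \ref{main} to the question of which supergroups carry a minimal twist, that is, a minimal fiber functor with unipotent Drinfeld element.

\begin{Proposition}
Let $\Phi$ be the fiber functor attached to an octuple.
\begin{enumerate}
\item $\Phi$ is minimal if and only if $G$ is generated by $\Gamma$, $T_s$, $K_r$ and $Y$.
\item If $\Phi$ is minimal and $G_0$ is reductive, then $r=0$ and $G=(\Gamma T_s)\ltimes Y$, with $[Y,Y]=0$ and $\beta$ a nondegenerate form. In particular, $\GL(m|n)$ with $m,n\ge1$ has no minimal twist.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $G'$ be the subgroup generated by the data. The support of $\Phi$ can be chosen inside $G'$. Apply the classification to the support. By uniqueness, the support contains a conjugate of the data, so it equals $G'$. This proves part 1.

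In part 2, $K_r$ is normal in $G_0=\Gamma T_sK_r$, so it is reductive. The first step in the proof of Proposition \ref{even} gives $r=0$. The rest follows from Definition \ref{triple}.
\end{proof}

Thus minimal twists of supergroups with reductive even part look like those of [EG3], with a torus added. We end with an example of a different kind. It shows that the odd part of a twist cannot in general be contracted together with $r$, which is why the Clifford layer needs its own treatment.

\begin{Example}\label{exotic}
Let $G=\GL(2|2)\times\GL(2|2)$ act on two copies $W_1,W_2$ of the exterior algebra on $\theta_1,\theta_2$. Let $\mathfrak a\subset\g$ be the abelian subalgebra of multiplication operators, and let $\partial_1,\partial_2$ be the odd derivatives, acting diagonally.

Let $\rho\in\Lambda^2\mathfrak a$ act on $W_1\ot W_2$ as multiplication by $(\theta_1-\theta_1')(\theta_2-\theta_2')$, and by zero on $W_i\ot W_i$. Put $\sigma=\partial_1\ot\partial_1+\partial_2\ot\partial_2$. For the grading by degree in $\theta$, the tensor $\rho$ has degree $2$ and $\sigma$ has degree $-2$. Moreover $\rho$ is invariant under the $\partial_i$. So
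$$J(\hbar)=e^{\hbar\rho/2}e^{\hbar\sigma/2}$$
is a twist which depends polynomially on $\hbar$.

Compose the odd-odd component of $\rho+\sigma$ with the ordinary trace form of $W_i$ to get an operator $N_i$ on $\g_1$. The operator $N_2N_1$ acts as $\pm4$ times a rotation of order $4$ on the span of the $\partial_j$, and likewise on the span of the $\theta_j$ acting on $W_1$. It has no other nonzero eigenvalues. So $\mathrm{tr}\,(N_2N_1)^2=-64$.

The same $G_0$-invariant polynomial, evaluated on $R(\hbar)-1$, is therefore a nonconstant polynomial in $\hbar$. Hence, for all but finitely many $\hbar$, no one-parameter subgroup of $G_0$ contracts $R(\hbar)$ to $1$, although each factor of $J(\hbar)$ can be contracted separately.
\end{Example}

\end{document}
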